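\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Gal}{\mathrm{Gal}}
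\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Class groups of rank three and Eisenstein ideals]{Quadratic class groups of rank three and non-rational Eisenstein maximal ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 11R29, Secondary: 11F33, 11G30, 11R23, 11R37}
\keywords{Class groups, Eisenstein ideal, Hyperelliptic Jacobians, Class field towers}

\begin{abstract}
Congruences between cusp forms and the Eisenstein series of a quadratic character are governed by the class group of a quadratic field. We prove that, for every odd integer $m$, the class groups of infinitely many imaginary quadratic fields contain $(\Z/m\Z)^3$, and those of infinitely many real quadratic fields contain $(\Z/m\Z)^2$. For general $m$, the ranks known before were two and one, and go back to Yamamoto (1970). It follows that, for every odd prime $\ell$, infinitely many imaginary quadratic fields have an infinite $\ell$-class field tower. We also obtain non-rational Eisenstein maximal ideals of residual characteristic $\ell$ at which the Hecke algebra needs at least six generators. The fields come from explicit hyperelliptic curves over $\Q$ whose Jacobians have three independent rational points of order $m$.
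\end{abstract}

\maketitle

\section{Introduction}

The prime $691$ of Ramanujan's congruence divides the class number of $\Q(\zeta_{691})$, and Ribet \cite{Ribet} showed how to pass from such a congruence to an ideal class. In weight two and prime level $N$, Mazur \cite{Mazur} proved that the Eisenstein congruences are measured by the numerator of $\frac{N-1}{12}$. He also proved that the completed Hecke algebra at an Eisenstein maximal ideal is generated by one element.

Call an Eisenstein maximal ideal \emph{non-rational} if its semisimple Galois representation is not the sum of the trivial and the cyclotomic character. Banerjee, Kumar and Majumdar \cite{BKM} study these ideals for $\Gamma_0(N)$, where generalized Bernoulli numbers take the place of Mazur's numerator. By Mazur and Wiles \cite{MW}, such a number records the \emph{order} of an arithmetic group, which in the simplest case is a part of a class group. The Hecke algebra is also sensitive to the \emph{structure} of that group. For instance, Wake \cite{Wake} obtains non-Gorenstein Hecke algebras from imaginary quadratic fields with non-cyclic class group.

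One is led to ask how many generators these groups can need when the residual characteristic $\ell$ is given. For the representation $1\oplus\chi$, with $\chi$ an odd quadratic character, this is the classical problem of finding quadratic fields with large $\ell$-class rank. Nagell \cite{Nagell} proved that every integer $m$ is the order of an ideal class in infinitely many imaginary quadratic fields. Yamamoto \cite{Yamamoto} obtained $(\Z/m\Z)^2$ for imaginary fields. For real fields, he and Weinberger \cite{Weinberger} obtained $\Z/m\Z$. Larger ranks are known for a few small primes, through the work of Craig \cite{Craig}, Mestre \cite{Mestre83,Mestre92} and others (see \cite{KL}). As far as we know, neither bound has been improved for general $m$.

We improve both of them for all odd $m$. Write $\Cl(F)$ for the class group of a number field $F$.

\begin{theorem}\label{main}
Let $m$ be an odd positive integer.
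\begin{enumerate}
\item There are infinitely many imaginary quadratic fields $F$ such that $\Cl(F)$ contains a subgroup isomorphic to $(\Z/m\Z)^3$.
\item There are infinitely many real quadratic fields $F$ such that $\Cl(F)$ contains a subgroup isomorphic to $(\Z/m\Z)^2$.
\end{enumerate}
\end{theorem}

Rank three is a threshold for class field towers. Koch and Venkov \cite{KV} proved that, for an odd prime $\ell$, an imaginary quadratic field whose class group has $\ell$-rank at least three has an infinite unramified pro-$\ell$ extension. Hence we obtain the following.

\begin{corollary}\label{towers}
For every finite set of odd primes, there are infinitely many imaginary quadratic fields whose $\ell$-class field tower is infinite for each $\ell$ in the set.
\end{corollary}

The geometric statement behind Theorem~\ref{main} is the following.

\begin{theorem}[a case of Theorem~\ref{torsion} in the text]\label{mainjac}
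For every odd positive integer $m$, there is a double cover $C_m$ of $\PP^1_\Q$, of genus $2m^2-1$, such that $\Jac(C_m)(\Q)$ contains $(\Z/m\Z)^3$.
\end{theorem}

Returning to Eisenstein congruences, let $\omega$ be the Teichm\"uller character modulo $\ell$.

\begin{theorem}\label{maineis}
Let $\ell$ be an odd prime. There are infinitely many odd quadratic characters $\chi$, of conductor $D$ say, with the following two properties.
\begin{enumerate}
\item The Kubota--Leopoldt function $L_\ell(s,\chi\omega)$ has $\lambda$-invariant at least $3$.
\item Let $\T$ be the ring generated by the $T_n$ with $\ell\nmid n$, acting on $S_2(\Gamma_1(\ell D))$. Then $\T$ has a non-rational Eisenstein maximal ideal $\m$ with
\[
\T/\m=\F_\ell,\qquad \rho_\m\simeq 1\oplus\overline{\chi},\qquad \dim_{\F_\ell}\m/(\m^2+\ell\T)\ge 6 .
\]
\end{enumerate}
\end{theorem}

We describe the method. Yamamoto's families are obtained by substituting an $m$-th power for a variable, that is, by pulling back a double cover along multiplication by $m$ on a torus. We use an elliptic curve $E$ in place of the torus. Two morphisms $P,Q$ from a curve $X$ to $E$ give a line bundle $\pair{P}{Q}$ on $X$, the pull-back of the Poincar\'e bundle. If $\pair{P}{Q}$ is trivial, then $\pair{R}{Q}$ is $m$-torsion on the cover of $X$ defined by $mR=P$. So a single curve with three independent morphisms $Q_1,Q_2,Q_3$ orthogonal to $P$ serves for all odd $m$ at once. We exhibit two such curves in \S\ref{sec:data}, one for each sign of the discriminant.

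Several ingredients are not new. Ideal classes attached to points of elliptic curves appear in work of Buell \cite{Buell}, Mazur and Tate \cite{MT}, and Soleng \cite{Soleng}. Morphisms along which the Poincar\'e bundle becomes trivial are the basis of the quadratic Chabauty method \cite{BD,EL}. Rubin and Silverberg \cite{RS} use fractional linear transformations to produce independent points on quadratic twists. The passage from torsion in a Jacobian to class groups follows Mestre \cite{Mestre83} and Gillibert and Levin \cite{GL}. For a recent analogue of Nagell's theorem for $K_2$, see Kimura \cite{Kimura}. Our contribution is the use of orthogonal morphisms to create torsion of arbitrary odd order, together with the two curves on which three such morphisms exist and the local conditions can be met. We do not treat even $m$, and we do not show that the ranks are unbounded.

\section{The Poincar\'e pairing on a curve}\label{sec:pairing}

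Curves are smooth, projective and geometrically connected, and we often specify them by affine equations or by function fields. Picard groups are written additively.

\subsection{The pairing}
Let $E$ be an elliptic curve with origin $O$, over a field or over $\Z[1/N]$. Let $\mathrm{add},\mathrm{pr}_1,\mathrm{pr}_2:E\times E\to E$ be the sum and the projections, and put
\[
\mathcal{P}=\mathrm{add}^*\cO(O)\otimes \mathrm{pr}_1^*\cO(O)^{-1}\otimes \mathrm{pr}_2^*\cO(O)^{-1}.
\]
For a scheme $Z$ over the base and $A,A'\in E(Z)$, define
\[
\pair{A}{A'}:=(A,A')^*\mathcal{P}\in\Pic(Z).
\]
This pairing is symmetric and commutes with pull-back in $Z$. It is bi-additive by the theorem of the cube.

Suppose that $Z$ is a curve over $\Qbar$ and that $T\in E(\Qbar)$ is viewed as a constant morphism. Then $\pair{T}{A}=A^*\cO((-T)-(O))$. Since $A_*A^*$ is multiplication by $\deg A$, we obtain the following.

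\begin{lemma}\label{inj}
If $A:Z\to E$ has degree a power of $2$, then $T\mapsto\pair{T}{A}$ is injective on the points of odd order of $E(\Qbar)$. \qed
\end{lemma}

\subsection{Two criteria for orthogonality}
From now on, $E$ is given over $\Q$ by $y^2=f(x)$, where $f$ is square-free of degree $3$ or $4$, and the origin is a rational ramification point of $x$. Thus negation on $E$ is $y\mapsto -y$. By the \emph{branch points of $E$} we mean the four branch points of $x:E\to\PP^1$.

\begin{lemma}\label{genuszero}
Let a finite group $\Gamma$ act faithfully on a curve $Z/\Q$, and assume that $Z/\Gamma$ has genus zero. Then $|\Gamma|$ kills every $\Gamma$-invariant class of degree zero in $\Pic(Z)$.
\end{lemma}

\begin{proof}
Let $c$ be such a class and let $\pi$ be the quotient map. Then $|\Gamma|c=\pi^*\pi_*c$, and $\pi_*c$ is a class of degree zero on a curve of genus zero.
\end{proof}

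\begin{proposition}\label{orth}
\begin{enumerate}
\item Let $q\in\Q[x]$ be a square-free quadratic polynomial prime to $f$, and let $H$ be the curve $v^2=f(x)q(x)$. Let $\pi:H\to E$ be a morphism over $\Q$ with $\pi(x,-v)=-\pi(x,v)$. On the curve
\[
Z:\quad y^2=f(x),\quad w^2=q(x),
\]
put $P=(x,y)$ and $Q=\pi(x,yw)$. Then $2\pair{P}{Q}=0$.
\item Let $\sigma\in\mathrm{PGL}_2(\Q)$ be an involution that exchanges two branch points of $E$ and does not preserve the set of all four. On the curve
\[
Z:\quad y^2=f(x),\quad y'^2=f(\sigma x),
\]
put $P=(x,y)$ and $Q=(\sigma x,y')$. Then $4\pair{P}{Q}=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Changing the sign of $w$, or of $y'$, fixes $P$ and negates $Q$. So $\pair{P}{Q}$ has degree zero in both cases, and it suffices to find a group as in Lemma~\ref{genuszero}.

In (1), the involution $y\mapsto -y$ negates both $P$ and $Q$, so it fixes $\pair{P}{Q}$. The quotient is the conic $w^2=q(x)$.

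In (2), let $\Gamma$ be the group of order $4$ generated by
\[
(x,y,y')\mapsto(x,-y,-y')\qquad\text{and}\qquad (x,y,y')\mapsto(\sigma x,y',y).
\]
The first map negates $P$ and $Q$ and the second exchanges them, so $\Gamma$ fixes $\pair{P}{Q}$. The function field of $Z/\Gamma$ is obtained from $\Q(x)^\sigma$ by adjoining $yy'$, whose square is the norm $f(x)f(\sigma x)$. The divisor of this norm on $\PP^1/\sigma$ is congruent modulo $2$ to the sum of the images of the four branch points. Two of these images coincide. Hence $Z/\Gamma$ is a double cover of a line with at most two branch points, and it has genus zero.
\end{proof}

\section{Admissible curves of rank three}\label{sec:data}

Let $q\in\Q[x]$ be a square-free quadratic polynomial prime to $f$. Let $p_1,\dots,p_k\in\Q[x]$ be such that $f,q,p_1,\dots,p_k$ are independent in $\Qbar(x)^\times/\Qbar(x)^{\times2}$. Define curves $B$ and $X$ by
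\[
\Q(B)=\Q(x,\sqrt{p_1},\dots,\sqrt{p_k}),\qquad \Q(X)=\Q(B)(y,w),\qquad y^2=f(x),\quad w^2=q(x).
\]
The Galois group of $X\to B$ is generated by
\[
\iota:(y,w)\mapsto(y,-w),\qquad \tau:(y,w)\mapsto(-y,w).
\]
The morphism $P=(x,y):X\to E$ has degree $2^{k+1}$. It is fixed by $\iota$ and negated by $\tau$.

\begin{definition}\label{adm}
The curve $X$, together with morphisms $Q_1,\dots,Q_r:X\to E$ over $\Q$, is \emph{admissible of rank $r$} if the following conditions hold.
\begin{enumerate}
\item[(A1)] The cover $B\to\PP^1$ is unramified outside the branch points of $E$.
\item[(A2)] For each $i$, we have $Q_i\circ\iota=Q_i\circ\tau=-Q_i$, and $4\pair{P}{Q_i}=0$ in $\Pic(X)$.
\item[(A3)] If $T_1,\dots,T_r\in E(\Qbar)$ have odd order and $\sum_i\pair{T_i}{Q_i}=0$ in $\Pic(X_{\Qbar})$, then every $T_i$ is zero.
\item[(A4)] There is a point $b_0\in B(\Q)$ above a root $e$ of $f$ such that $F_0:=\Q(\sqrt{q(e)})$ is a quadratic field, and no prime of bad reduction of $X$ or $E$ splits in $F_0$.
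\end{enumerate}
\end{definition}

To check good reduction we use a standard consequence of Abhyankar's lemma. Let $p$ be an odd prime. Suppose that $f,q,p_1,\dots,p_k$ are $p$-integral and non-zero modulo $p$, and that the branch points of $X\to\PP^1$ remain distinct modulo $p$. Then $X$ and $E$ have good reduction at $p$.

\subsection{The imaginary case}

\begin{proposition}\label{imag}
There is an admissible curve of rank $3$ with $k=1$ and $F_0=\Q(\sqrt{-3})$.
\end{proposition}

\begin{proof}
Take
\[
f=(x-1)(x-5)(3x^2+125),\qquad q=-5(x+1)(x+5),\qquad p_1=-5(x-1)(x-5).
\]
Let the origin of $E$ be $(5,0)$, and write $s=\sqrt{p_1}$. Condition (A1) is clear.

\smallskip
\emph{Step 1: the morphism $Q_1$.} We have $(yw/s)^2=f(-x)$. Put $Q_1=(-x,\,yw/s)$. The involution $x\mapsto -x$ exchanges the roots of $3x^2+125$ and does not preserve the roots of $f$. By Proposition~\ref{orth}(2), $4\pair{P}{Q_1}=0$.

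\smallskip
\emph{Step 2: the morphisms $Q_2$ and $Q_3$.} The curve
\[
H:\quad v^2=f(x)q(x)=-5(x^2-1)(x^2-25)(3x^2+125)
\]
has two quotients of degree $2$:
\begin{align*}
E_2:\ V^2&=-5(U-1)(U-25)(3U+125), & (U,V)&=(x^2,v),\\
E_3:\ V^2&=-5(1-U)(1-25U)(3+125U), & (U,V)&=(x^{-2},vx^{-3}).
\end{align*}
We take the point at infinity as the origin on each. We claim that $E_2$ and $E_3$ admit isogenies to $E$ over $\Q$ of degree a power of $2$.

Write $[a,b]$ for the elliptic curve $Y^2=Z(Z^2+aZ+b)$. It is $2$-isogenous to $[-2a,a^2-4b]$, and it is isomorphic to $[c^2a,c^4b]$ for $c\in\Q^\times$. The curve $Y^2=Z(\alpha Z^2+\beta Z+\gamma)$ is isomorphic to $[\beta,\alpha\gamma]$.
\begin{itemize}
\item On $E$, put $Z=(x-1)/(x-5)$. Up to a square factor, $f$ becomes $Z(200Z^2-280Z+128)$. So $E\simeq[-70,1600]$, which is $2$-isogenous to $[140,-1500]$.
\item On $E_3$, put $Z=1-25U$. Up to a square factor, the cubic becomes $Z(25Z^2+560Z-960)$. So $E_3\simeq[140,-1500]$.
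\item On $E_2$, put $Z=U-25$. The cubic becomes $Z(-15Z^2-1360Z-24000)$. So $E_2\simeq[-340,22500]$, which is $2$-isogenous to $[680,25600]\simeq[170,1600]$. The last curve is $Y^2=Z(Z+10)(Z+160)$. Replacing $Z$ by $Z-10$ turns it into $[140,-1500]$.
\end{itemize}
This proves the claim. By composition we get morphisms $\pi_2,\pi_3:H\to E$ over $\Q$, of degree a power of $2$, with $\pi_i(x,-v)=-\pi_i(x,v)$. Put $Q_i=\pi_i(x,yw)$ for $i=2,3$. By Proposition~\ref{orth}(1), $2\pair{P}{Q_i}=0$. Both $\iota$ and $\tau$ negate $yw$ and fix $s$, so (A2) holds.

\smallskip
\emph{Step 3: independence.} Each $Q_i$ has degree a power of $2$. Suppose that $\sum_i\pair{T_i}{Q_i}=0$ with the $T_i$ of odd order. The involution $s\mapsto-s$ of $X$ negates $Q_1$ and fixes $Q_2$ and $Q_3$. Hence $2\pair{T_1}{Q_1}=0$, and $T_1=0$ by Lemma~\ref{inj}. Since $X\to H$ has degree $4$, it follows that $\pair{T_2}{\pi_2}+\pair{T_3}{\pi_3}=0$ on $H$. The involution $(x,v)\mapsto(-x,v)$ fixes $\pi_2$ and negates $\pi_3$. So $T_2=T_3=0$ in the same way. This proves (A3).

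\smallskip
\emph{Step 4: the bad primes.} The branch points of $X\to\PP^1$ are $\pm1,\pm5$ and the roots of $3x^2+125$. This polynomial has discriminant $-1500$, and takes the values $128$ at $\pm1$ and $200$ at $\pm5$. So $X$ and $E$ have good reduction outside $\{2,3,5\}$. Let $b_0$ be the point $(x,s)=(5,0)$. Then $q(5)=-300$ and $F_0=\Q(\sqrt{-3})$. In this field $2$ and $5$ are inert and $3$ is ramified. This proves (A4).
\end{proof}

\subsection{The real case}

\begin{proposition}\label{real}
There is an admissible curve of rank $3$ with $k=2$ and $F_0=\Q(\sqrt{6})$.
\end{proposition}

\begin{proof}
Take
\[
f=x^3-x,\qquad q=3(9x^2-1),\qquad p_1=2x(x+1),\qquad p_2=2x(x-1).
\]
Let the origin of $E$ be at infinity, and write $s_1=\sqrt{p_1}$, $s_2=\sqrt{p_2}$ and $s_3=s_1s_2$. Condition (A1) is clear. The involutions
\[
\sigma_1x=\frac{3x+1}{3(x-1)},\qquad \sigma_2x=\frac{1-3x}{3(x+1)},\qquad \sigma_3x=-\frac{1}{3x}
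\]
exchange $\infty$ with $1$, $-1$ and $0$ respectively. None of them preserves $\{0,\pm1,\infty\}$. We compute
\[
f(\sigma_1x)=\frac{8q}{81(x-1)^3},\qquad f(\sigma_2x)=\frac{8q}{81(x+1)^3},\qquad f(\sigma_3x)=\frac{q}{81x^3}.
\]
Modulo $\Q(x)^{\times2}$, the functions $(ys_1)^2$, $(ys_2)^2$, $(ys_3)^2$ are $2(x-1)$, $2(x+1)$, $x$. Hence $f(\sigma_ix)=(g_i\,yws_i)^2$ for some $g_i\in\Q(x)^\times$. Put $Q_i=(\sigma_ix,\,g_i\,yws_i)$. Condition (A2) follows from Proposition~\ref{orth}(2).

Each $Q_i$ has degree $8$, and $\Gal(X/\PP^1)\simeq(\Z/2\Z)^4$ acts on $Q_1,Q_2,Q_3$ through three distinct characters. So, for $T_i$ of odd order, the classes $\pair{T_i}{Q_i}$ lie in distinct eigenspaces of the odd torsion of $\Pic(X_{\Qbar})$. Lemma~\ref{inj} now gives (A3).

The branch points $0,\pm1,\pm\frac13,\infty$ are distinct modulo every prime $p\ge5$. Let $b_0$ be the point $(x,s_1,s_2)=(1,2,0)$. Then $q(1)=24$, and both $2$ and $3$ ramify in $F_0=\Q(\sqrt6)$. This proves (A4).
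\end{proof}

\section{Torsion subgroups associated with an admissible curve}\label{sec:torsion}

Fix an admissible curve $X$ of rank $r$ and an odd positive integer $m$. Put
\[
X_m:=\{(z,R)\in X\times E : P(z)=mR\}.
\]
This is an \'etale cover of $X$. It is geometrically connected, because $\deg P$ is prime to $m^2$. Over $\Qbar$ it is Galois with group $E[m]$, acting by translation on $R$. We regard $R$ and the $Q_i$ as morphisms $X_m\to E$, and we lift the two involutions by
\[
\iota(z,R)=(\iota z,R),\qquad \tau(z,R)=(\tau z,-R).
\]
Define
\[
C_m:=X_m/\langle\tau\rangle,\qquad B_m:=X_m/\langle\iota,\tau\rangle .
\]
Then $\Q(C_m)=\Q(B_m)(w)$.

\begin{lemma}\label{base}
The curve $B_m$ is isomorphic to $\PP^1_\Q$, and it has a rational point $b_m$ above $b_0$. The curve $C_m$ has genus $2^km^2-1$.
\end{lemma}

\begin{proof}
The ramification indices of $B\to\PP^1$ are at most $2$. By (A1), the cover $X/\langle\iota\rangle\to E$ is therefore unramified. So $X/\langle\iota\rangle$ has genus one, and so does its \'etale cover $X_m/\langle\iota\rangle$. On the latter curve, $\tau$ negates the pull-back by $R$ of an invariant differential. Hence $B_m$ has genus zero.

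Let $\phi_m\in\Q(x)$ be the function of degree $m^2$ with $x(mR)=\phi_m(x(R))$. The curve $B_m$ is the normalization of the fibre product of $x:B\to\PP^1$ and $\phi_m:\PP^1\to\PP^1$. The point $(e,0)\in E$ is killed by $2$ and $m$ is odd. So $\phi_m(e)=e$, and $\phi_m$ is unramified at $e$. Thus $(b_0,e)$ is a smooth rational point of the fibre product, which we take as $b_m$. In particular $B_m\simeq\PP^1_\Q$.

The map $x:B_m\to\PP^1$ has degree $2^km^2$ and is unramified outside the branch points of $E$. So $q(x)$ has $2^{k+1}m^2$ simple zeros on $B_m$, and its poles have even order. The Hurwitz formula gives the genus of $C_m$.
\end{proof}

Put $c_i:=\pair{R}{Q_i}\in\Pic(X_m)$. By (A2),
\begin{equation}\label{ci}
4mc_i=4\pair{P}{Q_i}=0,\qquad \tau^*c_i=c_i,\qquad \iota^*c_i=-c_i .
\end{equation}

\begin{proposition}\label{indep}
If $n_1,\dots,n_r$ are integers with $\sum_in_ic_i=0$ in $\Pic(X_{m,\Qbar})$, then $m$ divides every $n_i$.
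\end{proposition}

\begin{proof}
We work over $\Qbar$. Put $Q=\sum_in_iQ_i$, so that $\pair{R}{Q}=0$. Let $T\in E(\Qbar)$ have order $m$. Translation by $T$ on $X_m$ fixes $Q$ and replaces $R$ by $R+T$. Hence $\pair{R+T}{Q}=0$. Subtracting, we see that the class $\pair{T}{Q}\in\Pic(X)$ becomes trivial on $X_m$.

The kernel of $\Pic(X)\to\Pic(X_m)$ consists of the eigensheaves for $E[m]$ in the direct image of $\cO_{X_m}$. The involution $\iota$ fixes each of them, because its lift to $X_m$ commutes with $E[m]$. On the other hand, $\iota$ negates $\pair{T}{Q}$. So this class is killed by $2$ and by $m$, and
\[
\sum_i\pair{n_iT}{Q_i}=\pair{T}{Q}=0\quad\text{in }\Pic(X).
\]
By (A3), $n_iT=0$ for every $i$.
\end{proof}

\begin{theorem}\label{torsion}
The group $\Jac(C_m)(\Q)$ contains a subgroup isomorphic to $(\Z/m\Z)^r$.
\end{theorem}

\begin{proof}
Let $\gamma_i\in\Pic(C_m)$ be the norm of $4c_i$. By \eqref{ci}, $m\gamma_i=0$, and the pull-back of $\gamma_i$ to $X_m$ is $8c_i$. As $m$ is odd, Proposition~\ref{indep} shows that the $\gamma_i$ are independent over $\Z/m\Z$.
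\end{proof}

Theorem~\ref{mainjac} follows from Theorem~\ref{torsion}, Lemma~\ref{base} and Proposition~\ref{imag}.

\section{Class groups of quadratic fields}\label{sec:class}

We keep the notation of \S\ref{sec:torsion}. Let $N$ be the product of the primes of bad reduction of $X$ and $E$. It does not depend on $m$.

\subsection{Functions whose values generate $m$-th powers of ideals}

\begin{proposition}\label{functions}
There are functions $u_1,\dots,u_r\in\Q(C_m)^\times$ with the following properties.
\begin{enumerate}
\item $u_i\circ\iota=u_i^{-1}$.
\item The $u_i$ generate a subgroup isomorphic to $(\Z/m\Z)^r$ in $\Qbar(C_m)^\times/\Qbar(C_m)^{\times m}$.
\item For all but finitely many $z\in C_m(\Qbar)$, the value $u_i(z)$ is finite and non-zero, and its valuation at every prime of $\Q(z)$ not dividing $N$ is a multiple of $m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cX$ and $\cE$ be the smooth proper models of $X$ and $E$ over $\Z[1/N]$. An abelian scheme is the N\'eron model of its generic fibre \cite[\S1.2]{BLR}, so $P$ and the $Q_i$ extend to morphisms $\cX\to\cE$. The scheme $\cX$ is regular, and its closed fibres are integral principal divisors. Hence $\Pic(\cX)\to\Pic(X)$ is injective, and $4\pair{P}{Q_i}=0$ in $\Pic(\cX)$.

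Let $\cX_m\subset\cX\times\cE$ be defined by $P(z)=mR$. It is proper over $\Z[1/N]$, with generic fibre $X_m$. It need not be smooth at the primes dividing $m$, but the pairing of \S\ref{sec:pairing} is bi-additive on any scheme. So a line bundle $\mathcal{L}_i$ of class $4\pair{R}{Q_i}$ on $\cX_m$ satisfies $\mathcal{L}_i^{\otimes m}\simeq\cO_{\cX_m}$. Fix such an isomorphism and a non-zero rational section $\theta_i$ of $\mathcal{L}_i$ on $X_m$. Let $h_i\in\Q(X_m)^\times$ be the function corresponding to $\theta_i^{\otimes m}$.

Let $K$ be a number field, and let $\tilde z\in X_m(K)$ lie outside the divisor of $\theta_i$. By properness, $\tilde z$ extends to a point of $\cX_m$ over $\cO_K[1/N]$. Then $\theta_i(\tilde z)$ is a non-zero rational section of the line bundle $\tilde z^*\mathcal{L}_i$ on $\operatorname{Spec}\cO_K[1/N]$. The divisor of $h_i(\tilde z)$ is $m$ times the divisor of this section. Thus
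\begin{equation}\label{val}
m\mid \operatorname{ord}_{\mathfrak p}h_i(\tilde z)\qquad\text{for every prime }\mathfrak p\nmid N\text{ of }K.
\end{equation}

Now put
\[
u_i:=\frac{h_i\cdot(h_i\circ\tau)}{(h_i\circ\iota)\cdot(h_i\circ\iota\tau)} .
\]
This function is $\tau$-invariant, so it lies in $\Q(C_m)$, and it satisfies (1). By \eqref{ci}, its divisor on $X_m$ is $m$ times a divisor of class $16c_i$. If $\prod_iu_i^{n_i}$ is an $m$-th power in $\Qbar(C_m)$, then $\sum_i16n_ic_i=0$, and Proposition~\ref{indep} gives $m\mid n_i$. This proves (2).

Finally, a point $z$ of $C_m$ lifts to a point $\tilde z$ of $X_m$ over an extension $K/\Q(z)$ of degree at most $2$. Apply \eqref{val} to $\tilde z$, $\tau\tilde z$, $\iota\tilde z$ and $\iota\tau\tilde z$. The ramification indices of $K/\Q(z)$ are prime to $m$, so (3) follows.
\end{proof}

\subsection{Specialization}
We use Hilbert's irreducibility theorem in the following form \cite[Chapter~3]{Serre}. Let $Y\to\PP^1$ be a finite morphism of curves over $\Q$, and let $K$ be a number field. For all $b\in\PP^1(\Q)$ outside a thin set, the fibre of $Y_K$ above $b$ is the spectrum of a field. Moreover, for any finite set $S$ of places, the complement of a thin set is dense in $\prod_{v\in S}\PP^1(\Q_v)$.

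\begin{theorem}\label{special}
Suppose that there is an admissible curve of rank $r$ with associated field $F_0$, and let $m$ be odd.
\begin{enumerate}
\item If $F_0$ is imaginary, then $(\Z/m\Z)^r\subset\Cl(F)$ for infinitely many imaginary quadratic fields $F$.
\item If $F_0$ is real, then $(\Z/m\Z)^{r-1}\subset\Cl(F)$ for infinitely many real quadratic fields $F$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $K$ be any number field containing the $3m$-th roots of unity. It suffices to find one field $F\not\subset K$ with the required property.

By Proposition~\ref{functions}(2), adjoining $m$-th roots of $u_1,\dots,u_r$ to $\Q(C_m)$ gives a geometrically connected curve $Y$ of degree $2m^r$ over $B_m\simeq\PP^1_\Q$. Choose $b\in B_m(\Q)$ such that:
\begin{itemize}
\item the fibre of $Y_K$ above $b$ is the spectrum of a field;
\item the points of $C_m$ above $b$ are not among the exceptions in Proposition~\ref{functions}(3);
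\item for $v=\infty$ and for each $v\mid N$, the point $b$ is so close to $b_m$ that $q(x(b))/q(e)$ is a square in $\Q_v^\times$.
\end{itemize}
Let $z\in C_m$ lie above $b$, and put $F=\Q(z)=\Q(\sqrt{q(x(b))})$ and $\alpha_i=u_i(z)\in F^\times$.

By the first condition, $F$ is a quadratic field not contained in $K$, and the $m$-th roots of the $\alpha_i$ generate an extension of $FK$ of degree $m^r$. By Kummer theory over $FK$, the $\alpha_i$ generate a subgroup $A\simeq(\Z/m\Z)^r$ of $F^\times/F^{\times m}$. By the third condition and (A4), $F$ has the same signature as $F_0$, and no prime dividing $N$ splits in $F$.

The Galois conjugate of $z$ is $\iota z$. So Proposition~\ref{functions}(1) shows that $\alpha_i$ has norm $1$. It is therefore a unit at every non-split prime, and in particular at the primes dividing $N$. At all other primes its valuation is a multiple of $m$, by Proposition~\ref{functions}(3). Hence $(\alpha_i)=\mathfrak a_i^m$ for a fractional ideal $\mathfrak a_i$, and we obtain a homomorphism
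\[
A\longrightarrow\Cl(F),\qquad \alpha_i\longmapsto[\mathfrak a_i].
\]
Its kernel is contained in the image of $\cO_F^\times$ in $F^\times/F^{\times m}$.

If $F$ is imaginary, this image is trivial, since $m$ is odd and $F\neq\Q(\sqrt{-3})$. This proves (1). If $F$ is real, the image is cyclic. A cyclic subgroup of $(\Z/m\Z)^r$ lies in a direct summand isomorphic to $\Z/m\Z$. A complementary summand then injects into $\Cl(F)$, which proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{special} to the curves of Propositions~\ref{imag} and~\ref{real}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{towers}]
Let $m$ be the product of the given primes, and combine Theorem~\ref{main}(1) with the theorem of Koch and Venkov recalled in the introduction.
\end{proof}

\section{Non-rational Eisenstein maximal ideals}\label{sec:eis}

Let $\ell$ be an odd prime. Let $F$ be an imaginary quadratic field of discriminant $-D$ and character $\chi$, and let $\T$ be as in Theorem~\ref{maineis}. The next proposition uses only the classical congruence between theta series and the Eisenstein series of weight one.

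\begin{proposition}\label{hecke}
Suppose that $G:=\Cl(F)/\Cl(F)^\ell$ has dimension $r\ge2$ over $\F_\ell$. Then $\T$ has a maximal ideal $\m$ with $\T/\m=\F_\ell$, $\rho_\m\simeq1\oplus\overline\chi$ and
\[
\dim_{\F_\ell}\m/(\m^2+\ell\T)\ge \frac{r(r+1)}{2}.
\]
\end{proposition}

\begin{proof}
Let $\Lambda$ be the quotient of $\Z_\ell[G]$ by the element $\sum_{g\in G}g$, and consider
\[
\Theta=\sum_{0\ne\mathfrak b\subset\cO_F}[\mathfrak b]\,e^{2\pi i\,\mathrm{N}(\mathfrak b)z},
\]
viewed as a formal Fourier series with coefficients in $\Lambda$. For each non-trivial character $\psi$ of $G$ we have $\psi^2\neq1$. So $\psi(\Theta)$ is Hecke's cuspidal eigenform of weight one, level $D$ and character $\chi$.

Let $E_1$ be the Eisenstein series of weight one, level $\ell$ and character $\omega^{-1}$ with constant term $1$. Its Fourier expansion is congruent to $1$ modulo $\ell$. Then $\Theta E_1$ is a cusp form of weight two, level $\ell D$ and character $\chi\omega^{-1}$, with coefficients in $\Lambda$. For $p\ne\ell$ we have $\chi\omega^{-1}(p)\,p\equiv\chi(p)\pmod\ell$. Hence $\Theta E_1$ is, modulo $\ell$, a normalized eigenform for $\T$ with the same eigenvalues as $\Theta$.

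Let $J$ be the augmentation ideal of $\F_\ell[G]$. Since $\sum_gg\in J^{r(\ell-1)}\subset J^3$, these eigenvalues define a ring homomorphism
\[
\kappa:\T\longrightarrow\F_\ell[G]/J^3 .
\]
For a prime $p\ne\ell$, the element $\kappa(T_p)$ is $0$ if $p$ is inert in $F$, and $1$ if $p$ is ramified. If $p$ splits, and a prime above it has class $g\in G$, then
\[
\kappa(T_p)=g+g^{-1}\equiv2+(g-1)^2\pmod{J^3}.
\]
Every $g$ occurs, by Chebotarev's theorem. The elements $(g-1)^2$ span $J^2/J^3\simeq\operatorname{Sym}^2G$, because $\ell$ is odd. Thus the image of $\kappa$ is $\F_\ell\oplus J^2/J^3$, in which $J^2/J^3$ is an ideal of square zero.

Put $\m=\kappa^{-1}(J^2/J^3)$. Then $T_p\equiv1+\chi(p)\pmod\m$ for $p\ne\ell$, so $\rho_\m\simeq1\oplus\overline\chi$. Moreover $\m/(\m^2+\ell\T)$ surjects onto $\operatorname{Sym}^2G$, which has dimension $r(r+1)/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{maineis}]
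Take the fields $F$ of Theorem~\ref{main}(1) with $m=\ell$. Part (2) is Proposition~\ref{hecke} with $r\ge3$. The ideal $\m$ is non-rational, since $\overline\chi$ is the cyclotomic character modulo $\ell$ only for $\ell=3$ and $F=\Q(\sqrt{-3})$.

For part (1), let $X^-$ be the minus part of the unramified Iwasawa module of the cyclotomic $\Z_\ell$-extension of $F$. Its $\mu$-invariant vanishes by the theorem of Ferrero and Washington, and it has no non-zero finite submodule. So it is free over $\Z_\ell$, and its rank is the $\lambda$-invariant of $L_\ell(s,\chi\omega)$ \cite[Chapters 7 and 13]{Washington}. The extension is totally ramified at the primes above $\ell$. Hence $X^-$ surjects onto the $\ell$-part of $\Cl(F)$, and $\lambda\ge3$.
\end{proof}

\section{Explicit equations}

We end by writing out the curves and the fields obtained from Proposition~\ref{imag}. The conic $B$ is parametrized by
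\[
x=\frac{5(4u^2+1)}{4u^2+5},\qquad s=\frac{40u}{4u^2+5},
\]
and $b_0$ is the point $u=\infty$. In this coordinate,
\[
3x^2+125=\frac{800\,(4u^4+7u^2+4)}{(4u^2+5)^2},\qquad q(x)=-\frac{100\,(4u^2+3)(12u^2+5)}{(4u^2+5)^2}.
\]
So $X/\langle\iota\rangle$ is a quadratic twist of the curve $\eta^2=u^4+\frac74u^2+1$. Take $(0,1)$ as the origin of this curve. For odd $m$, let $L_m(u)\in\Q(u)$ be the $u$-coordinate of $m\cdot(u,\eta)$. The origin maps to a $2$-torsion point of $E$, so $x(L_m(u))=\phi_m(x(u))$. Therefore $u\mapsto(L_m(u),x(u))$ identifies $\PP^1$ with $B_m$.

\begin{example}
The curve of Theorem~\ref{mainjac} is
\[
C_m:\quad W^2=-\bigl(4L_m(u)^2+3\bigr)\bigl(12L_m(u)^2+5\bigr).
\]
For instance,
\[
L_3(u)=\frac{u\,(3+7u^2+6u^4-u^8)}{1-6u^4-7u^6-3u^8}.
\]
Let $u\in\Q$ be such that $1/u$ is sufficiently close to $0$ in $\Q_2$, $\Q_3$ and $\Q_5$. The condition at the real place holds automatically here. The proof of Theorem~\ref{special} shows that, for all such $u$ outside a thin set, the class group of
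\[
\Q\Bigl(\sqrt{-\bigl(4L_m(u)^2+3\bigr)\bigl(12L_m(u)^2+5\bigr)}\Bigr)
\]
contains $(\Z/m\Z)^3$.
\end{example}

\begin{thebibliography}{99}

\bibitem{BD} J. S. Balakrishnan and N. Dogra, \emph{Quadratic Chabauty and rational points, I: $p$-adic heights}, Duke Math. J. \textbf{167} (2018).

\bibitem{BKM} D. Banerjee, N. Kumar and D. Majumdar, \emph{Cuspidal subgroups associated with non-rational Eisenstein maximal ideals}, arXiv preprint (2021).

\bibitem{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{Buell} D. A. Buell, \emph{Elliptic curves and class groups of quadratic fields}, J. London Math. Soc. (2) \textbf{15} (1977).

\bibitem{Craig} M. Craig, \emph{A construction for irregular discriminants}, Osaka J. Math. \textbf{14} (1977).

\bibitem{EL} B. Edixhoven and G. Lido, \emph{Geometric quadratic Chabauty}, J. Inst. Math. Jussieu \textbf{22} (2023).

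\bibitem{GL} J. Gillibert and A. Levin, \emph{Pulling back torsion line bundles to ideal classes}, Math. Res. Lett. \textbf{19} (2012).

\bibitem{Kimura} I. Kimura, \emph{Real quadratic fields whose tame kernel has order divisible by a given prime}, arXiv:2612.43747.

\bibitem{KV} H. Koch and B. B. Venkov, \emph{\"Uber den $p$-Klassenk\"orperturm eines imagin\"ar-quadratischen Zahlk\"orpers}, Ast\'erisque \textbf{24--25} (1975).

\bibitem{KL} K. Kulkarni and A. Levin, \emph{Hilbert's irreducibility theorem and ideal class groups of quadratic fields}, Acta Arith. \textbf{205} (2022).

\bibitem{Mazur} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES \textbf{47} (1977).

\bibitem{MT} B. Mazur and J. Tate, \emph{Canonical height pairings via biextensions}, in Arithmetic and geometry, Vol.~I, Progr. Math. \textbf{35}, Birkh\"auser, 1983.

\bibitem{MW} B. Mazur and A. Wiles, \emph{Class fields of abelian extensions of $\Q$}, Invent. Math. \textbf{76} (1984).

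\bibitem{Mestre83} J.-F. Mestre, \emph{Courbes elliptiques et groupes de classes d'id\'eaux de certains corps quadratiques}, J. Reine Angew. Math. \textbf{343} (1983).

\bibitem{Mestre92} J.-F. Mestre, \emph{Corps quadratiques dont le $5$-rang du groupe des classes est $\ge 3$}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{315} (1992).

\bibitem{Nagell} T. Nagell, \emph{\"Uber die Klassenzahl imagin\"ar-quadratischer Zahlk\"orper}, Abh. Math. Sem. Univ. Hamburg \textbf{1} (1922).

\bibitem{Ribet} K. A. Ribet, \emph{A modular construction of unramified $p$-extensions of $\Q(\mu_p)$}, Invent. Math. \textbf{34} (1976).

\bibitem{RS} K. Rubin and A. Silverberg, \emph{Rank frequencies for quadratic twists of elliptic curves}, Experiment. Math. \textbf{10} (2001).

\bibitem{Serre} J.-P. Serre, \emph{Topics in Galois theory}, 2nd ed., A K Peters, 2008.

\bibitem{Soleng} R. Soleng, \emph{Homomorphisms from the group of rational points on elliptic curves to class groups of quadratic number fields}, J. Number Theory \textbf{46} (1994).

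\bibitem{Wake} P. Wake, \emph{Eisenstein Hecke algebras and conjectures in Iwasawa theory}, Algebra Number Theory \textbf{9} (2015); arXiv:1401.3764.

\bibitem{Washington} L. C. Washington, \emph{Introduction to cyclotomic fields}, 2nd ed., Springer, 1997.

\bibitem{Weinberger} P. J. Weinberger, \emph{Real quadratic fields with class numbers divisible by $n$}, J. Number Theory \textbf{5} (1973).

\bibitem{Yamamoto} Y. Yamamoto, \emph{On unramified Galois extensions of quadratic number fields}, Osaka J. Math. \textbf{7} (1970).

\end{thebibliography}

\end{document}
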